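\documentclass[11pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,url}
\numberwithin{equation}{section}
\newtheorem{mainthm}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\def\Z{\mathbb Z}\def\C{\mathbb C}\def\Q{\mathbb Q}
\def\Y{\mathcal Y}\def\D{\mathcal D}\def\A{\mathcal A}\def\O{\mathcal O}
\def\l{\lambda}\def\s{\mathsf s}\def\c{\mathsf c}

\begin{document}

\title{The Homflypt polynomial and the invariants from the Yokonuma--Hecke algebras do not detect the unknot}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{57K14, 57K10, 20C08}
\keywords{Homflypt polynomial, Yokonuma--Hecke algebras, unknot detection, skein theory, Brunnian braids.}

\begin{abstract}
We prove that infinitely many knots have Homflypt polynomial $1$. More precisely, we show that there is a knot in the solid torus which lies in no ball but has the skein class of a trivial circle. It follows that neither the Homflypt polynomial nor its $3$-variable generalization $\Theta$, which comes from the Yokonuma--Hecke algebras, detects any link, and that for every $n\geq2$ some non-split link has the same invariants as the $n$-component unlink. The proof realizes addition and multiplication by operations on tangles, and uses them to solve a linear equation in the skein.
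\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

Whether the Homflypt polynomial $P$ \cite{homfly,pt,jo} recognizes the unknot has been asked ever since its discovery. Recent papers still treat the question as open \cite{ito,ma}.

Several kinds of coincidences are known. T.~Kanenobu \cite{kan} found infinitely many knots sharing one non-trivial value of $P$, and Y.~Matsushima \cite{ma} has found further families. A.~Kawauchi \cite{kaw} showed that any finite number of coefficient polynomials of $P$ can be imitated, and T.~Ito \cite{ito} extended this to braided satellites. For the Jones polynomial, M.~Thistlethwaite \cite{th} and S.~Eliahou, L.~Kauffman and M.~Thistlethwaite \cite{ekt} constructed non-trivial links with the polynomial of an unlink. Building on S.~Bigelow's element of the Burau kernel \cite{big}, Q.~Ren \cite{ren} gave an annular knot of wrapping number $4$ whose bracket has annular degree at most $2$.

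M.~Chlouveraki, J.~Juyumaya, K.~Karvounis and S.~Lambropoulou \cite{cjkl} obtained from the Yokonuma--Hecke algebras a link invariant $\Theta(q,\l,E)$ which is strictly stronger than $P$. By W.~B.~R.~Lickorish's appendix to \cite{cjkl}, and independently by \cite{pw},
\begin{equation}\tag{$*$}\label{lick}
\text{$\Theta(L)$ is determined by the linking numbers of $L$ and the values of $P$ on its sublinks.}
\end{equation}
Already the Jones specialization of $\Theta$ tells Thistlethwaite's link from the unlink \cite{gl}. One of the hopes expressed in \cite{cjkl} was to understand the topological limitations of these invariants. We prove the following.

\begin{mainthm}\label{T1}
There are infinitely many knots $K$ with $P(K)=1$.
\end{mainthm}

These knots are satellites with a single pattern, which is invisible to the skein relation.

\begin{mainthm}\label{T2}
There is a knot $J$ in a standard solid torus $V\subset S^3$ such that $J$ is unknotted in $S^3$, $J$ lies in no ball of $V$, and $J$ has the class of a trivial circle in the Homflypt skein module of $V$.
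\end{mainthm}

\begin{mainthm}\label{T3}
Let $L$ be a non-empty oriented link.
\begin{enumerate}
\item Infinitely many links have the same values of $P$ and $\Theta$ as $L$.
\item Some non-split link has the same values of $P$ and $\Theta$ as the split union of $L$ and an unknot.
\end{enumerate}
In particular, neither $P$ nor $\Theta$ detects any unlink.
\end{mainthm}

The knots of Theorem~\ref{T1} have trivial Alexander, Jones and $\mathfrak{sl}_N$ polynomials for all $N$ at once. The theorem therefore contradicts the claim of the preprint \cite{cc} that the Jones polynomial detects the unknot. Our proof is an existence proof, and we do not exhibit a diagram.

The idea is to attach a rational function $X$ to certain $3$-string tangles. Brunnian braids give a way of adding these functions, up to a fixed factor. The output of an addition can be used as a new input only if its class is a combination of planar diagrams, and we enforce this with an explicit annular tangle, the \emph{hexagon}. A valuation argument then shows that every element of a large ring is a sum of boundedly many differences of values of $X$. This allows us to solve the linear equation which says that a certain tangle is trivial in the skein.

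Several ingredients are classical. Braid commutators are used as in \cite{st,ak}. Diagrams made of antiparallel twists are the matched diagrams of \cite{ds}, and we evaluate them by the Potts model \cite[Ch.~12]{ba}. The action of annular diagrams modulo cups goes back to \cite{jo2}. The cancellation in the hexagon is of the same kind as the cancellation of a top coefficient in \cite{big,ren}.

Section~\ref{S1} sets up the skein calculus and Section~\ref{S2} introduces the hexagon. Multiplication and addition are constructed in Section~\ref{S3}. Section~\ref{S4} contains the algebraic part of the argument, and the theorems are proved in Section~\ref{S5}. We end with some questions in Section~\ref{S6}.

\section{Tangles and plane graphs}\label{S1}

We use the variables $q,\l$ of \cite{cjkl}, but here $z$ stands for $q-q^{-1}$. Put
$$\mu=\frac{\l^{-1/2}-\l^{1/2}}{z},\qquad Q=\mu^2,\qquad w=Q^{-1}=\frac{\l z^2}{(1-\l)^2},\qquad \nu=1-w,$$
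and let $\Lambda=\Z[\l^{\pm1},w]$ and $F=\Q(\l,w)$. The skein relation reads $T_+=\l T_-+(1-\l)\mu^{-1}T_0$, and a trivial circle counts as $\mu$. The value of $P$ on a knot lies in $\Z[\l^{\pm1},z^2]$.

\subsection{Skein spaces}
Unless stated otherwise, a tangle lies in a ball and has alternately oriented endpoints on the equator. We use the same letter for a tangle and its skein class. The skein has a basis consisting of one descending tangle for each matching of incoming with outgoing endpoints \cite{mt}. For six endpoints there are five planar basis tangles and one more. A class is \emph{planar} if it is a combination of planar diagrams.

\begin{lemma}\label{int}
Fix a closure of the ball. If the closure of $T$ has $c$ components, put $\widehat T=\mu^{1-c}T$. Then $\widehat T$ is a $\Lambda$-linear combination of the elements $\widehat B$, for $B$ in the basis. If $T$ arises from a tangle with $c=1$ by $s$ oriented band surgeries, then $\mu^{-s}T\in\Lambda\widehat T$.
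\end{lemma}

\begin{proof}
The skein relation becomes $\widehat T_+=\l\widehat T_-+(1-\l)w^{\epsilon}\widehat T_0$ with $\epsilon\in\{0,1\}$, and trivial circles do not affect $\widehat T$. For the last claim, $s+1-c$ is even and non-negative.
\end{proof}

This lemma is the reason why the constants below lie in $\Lambda$, and we will not repeat it each time.

A \emph{band} is a pair of adjacent, oppositely oriented strands. We regard $2$-string tangles as inserted in a horizontal band and compose them horizontally. Let $I$ be the band itself and let $U$ be the cut band, made of two caps. Then $e=U/\mu$ and $p=I-e$ are orthogonal idempotents, and we write $T=t_0e+t_1p$. The positive full twist is $\tau=e+\l p$. Let $T^\dagger$ be $T$ rotated by a right angle, with all orientations reversed. This operation exchanges $I$ and $U$.

\begin{defn}
A $2$-string tangle $T$ is \emph{pinned} if capping both ends of the band gives the unknot. Its class is then $I+y(T)p$, with $y(T)\in(\l-1)\Lambda$. We denote by $\Y$ the set of non-zero values $y(T)$.
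\end{defn}

Products of pinned tangles are pinned, and $\l^m-1\in\Y$ for $m\neq0$. The closures of $e$ and $p$ along the band are $1$ and $Q-1$. Hence, for pinned $T$ and $T'$, the closure of $T^\dagger T'$ along the band is a knot with
\begin{equation}\label{pairing}
P=1-\nu\,y(T)\,y(T').
\end{equation}

\subsection{Plane graphs}
A plane graph determines a tangle. Each vertex becomes a disc, each edge becomes a band containing a $2$-string tangle, and we take the boundary. A \emph{terminal} is a vertex whose disc touches the boundary of the diagram, and it contributes two endpoints.

For $b=\l^m$, let $\s(b)$ be an edge containing $\tau^m$ and let $\c(b)$ be an edge containing $(\tau^{-m})^\dagger$. The following moves are isotopies. Two $\s$-edges in series multiply, and so do two parallel $\c$-edges. An edge $\s(1)$ may be contracted. We may delete an edge $\c(1)$, a $\c$-loop bounding an empty face, or a pendant edge containing a pinned tangle.

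Expanding all edges in $I$ and $U$ gives the Potts model. One colours the vertices with $Q$ colours, sums over the colours of the non-terminals, and gives an edge with end colours $x,x'$ the weight
$$\s(b):\ b[x=x']+(1-b)w,\qquad \c(b):\ b^{-[x\neq x']},\qquad I+yp:\ (1+y)[x=x']-yw.$$
The edge $(I+yp)^\dagger$ has weight $1+y[x\ne x']$. A planar diagram corresponds, up to a power of $\mu$, to the indicator function of the equalities that it imposes on the terminals.

\begin{lemma}\label{amp}
Put $G=1-\l-\l z^2$. There is an operation $T\mapsto A(T)$ on $2$-string tangles which sends $I$ to a tangle isotopic to $I$, preserves pinned tangles, and sends the class $I+yp$ to $I+Gyp$. In particular $G\Y\subset\Y$.
\end{lemma}

\begin{proof}
Let $A(T)^\dagger$ be the graph with terminals $x_1,x_2$ and one more vertex $x$, with edges $T$ and $\c(\l^{-1})$ from $x$ to $x_1$, an edge $\c(\l)$ from $x$ to $x_2$, and an edge $\c(\l^{-1})$ from $x_1$ to $x_2$. If $T=I$, or if $x_1$ is identified with $x_2$, the $\c$-edges disappear. For different colours of $x_1$ and $x_2$ the weight is $1+y-yw(1+\l^2+(Q-2)\l)=1+Gy$.
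\end{proof}

We also need a tangle $K$ on a band and one neighbouring strand. It is the graph with terminals $x$ (the entrance of the band), $x'$ (its exit) and $r$ (bounded by the strand), one more vertex $x''$, and edges
$$xr:\ \c(\l^{-1}),\qquad xx':\ \s(\l),\qquad x'x'':\ \s(\l^{-1}),\qquad x''r:\ \c(\l).$$
If the exit is capped, the edges cancel in pairs and the band retracts through $K$.

The weight of $K$ is $(\l[x=x']+(1-\l)w)\,(1+z^2+(1-\l^{-1})[x'=r])\,\l^{-[x=r]}$. Expanding it gives
\begin{equation}\label{kernel}
Kp=\l(1+z^2)\big(p+(\theta-1)\Pi\big),\qquad \theta=1-\nu(1-\l^{-1})^2 .
\end{equation}
Here $\Pi=\nu^{-1}p\,[x=r]\,p$ is an idempotent which factors through a single strand.

\section{The hexagon}\label{S2}

\subsection{Boxes and controlled tangles}
A \emph{box} is a $3$-string tangle whose endpoints are grouped into three bands $1,2,3$. Let $\delta_\emptyset$ consist of three caps. Let $\delta_{ij}$ be $\mu^{-1}$ times the diagram which joins the bands $i,j$ and caps the third. Let $\delta_{123}$ be $\mu^{-2}$ times the diagram which joins all three bands to one disc.

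\begin{defn}
A box $O$ is \emph{admissible} if its class is planar and attaching its three bands side by side to a disc gives the unknot. We write $h(O)$ and $k(O)$ for the coefficients of $\delta_{12}$ and $\delta_{123}$. They lie in $\Lambda$. When $k(O)\neq0$ we put $X(O)=h(O)/k(O)$.
\end{defn}

For pinned $T$, let $B(T)$ be the box which joins the bands $1,2$ through $T^\dagger$ and caps band $3$. It is admissible, with $h=-y(T)$ and $k=0$.

The second kind of tangle has endpoints $1,\dots,6$. We call $\{6,1\}$ its \emph{data band}, $\{2,3\}$ its \emph{control band} and $\{4,5\}$ its \emph{third band}.

\begin{defn}
Such a tangle is \emph{controlled} if capping the control band leaves a tangle isotopic to the two caps on $\{6,1\}$ and $\{4,5\}$.
\end{defn}

Twisting or knotting any of the three bands preserves this property. The basic example $D$ has a cap on the data band and a band $I$ from $\{2,3\}$ to $\{4,5\}$. Replacing this $I$ by $e$ or $p$ gives classes $D_e$ and $D_p$. Let $Y$ be the class of a disc joining the three bands, with $p$ inserted in each of them.

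\subsection{The annular tangle $H_n$}
Let $n\geq1$ and $a=\l^n$. In an annulus take outer terminals $v_1,v_2,v_3$ and inner terminals $u_1,u_2,u_3$. The inner ones carry the endpoints $\{1,2\}$, $\{3,4\}$, $\{5,6\}$. Join the six terminals in a cycle around the annulus as follows, drawing the $\c$-edge of each double edge on the outer side:
$$\begin{array}{c|c|c|c|c|c}
v_3u_1&u_1v_1&v_1u_2&u_2v_2&v_2u_3&u_3v_3\\\hline
\c(a)&\c(a^{-1}),\ \s(a^{-2})&\c(a^{-2}),\ \s(a^{-1})&\c(a^2)&\c(a)&\c(a^{-1})
\end{array}$$
Finally, insert an edge $\s(a^3)$ between $u_2$ and the inner boundary. Placing a tangle $N$ in the hole produces a box $H_n(N)$, whose band $i$ is at $v_i$.

\begin{prop}\label{hex}
\begin{enumerate}
\item The class of $H_n(N)$ is planar for every $N$.
\item If $N$ is controlled, then $H_n(N)$ is admissible.
\item We have $k(H_nD_e)=k(H_nD_p)=0$. Put $\gamma_n=h(H_nD_p)$. If $\mathfrak p$ is a prime of $\Lambda$ modulo which $\l$ is not a root of unity, then $\gamma_n\notin\mathfrak p$ for some $n$. Moreover, $\gamma_n\ne0$ for all $n$.
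\item $k(H_nY)$ is non-zero, even after the specialization $\l=q^{-4}$, $\mu=q+q^{-1}$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Expand the edges. A state with fewer than six through-strands has a cup on the outer boundary. It turns $N$ into a cup next to a $2$-string tangle, which has a planar class.

The remaining states are the two perfect matchings of the hexagon. They differ by a rotation through $2\pi/3$. This rotation acts trivially on the one-dimensional quotient of the skein by the planar classes, because $1$ is the only cube root of unity in $\Q(\l,\mu)$.

Write the class of each side as a multiple of $U+\phi I/\mu$. Then $\phi=b-1$ for $\c(b)$ and $\phi=Qb/(1-b)$ for $\s(b)$, and $1+\phi$ is multiplicative for parallel edges. With $\Delta=Q-(a-1)(a^2-1)$, the six values of $\phi$ are
$$a-1,\qquad \frac{a^{-1}\Delta}{a^2-1},\qquad \frac{a^{-2}\Delta}{a-1},\qquad a^2-1,\qquad a-1,\qquad a^{-1}-1 .$$
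The two matchings contribute $a^{-2}(a-1)\Delta$ and $-a^{-2}(a-1)\Delta$, so they cancel.

(2) Attaching the bands to a disc identifies $v_1,v_2,v_3$. The $\c$-edges then cancel in pairs, and the three $\s$-edges lie in series and cancel too. What remains closes $N$ by the arcs $(2,3)$, $(1,4)$, $(5,6)$. For controlled $N$ the result is the unknot.

(3) A cap on $\{6,1\}$ identifies $u_1$ with $u_3$. The two edges at $v_3$ cancel, so band $3$ is capped and $k=0$.

For $D_p$, the vertices $u_1$ and $u_2$ are coupled by the weight $1+(a^3-1)w-a^3[u_1=u_2]$. The total weight is $0$ when $v_1,v_2$ have the same colour, by the proof of (2). For different colours it is $\Gamma=(1+(a^3-1)w)P_1P_2-a^3P_3$, where
\begin{align*}
P_1&=a^{-3}+(1-a^{-2})\big(1+(a+a^{-1}-2)w\big),\\
P_2&=a^{-3}+(1-a^{-1})\big(1+(a^2+a^{-2}-2)w\big),\\
P_3&=a^{-3}\big(a^{-2}+(1-a^{-2})w\big)\big(a^{-1}+(1-a^{-1})w\big)+(1-a^{-2})(1-a^{-1})\big(w+(a^3-2)w^2\big).
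\end{align*}
Thus $\gamma_n=-\Gamma(\l^n,w)$. The lowest term of $\Gamma$ in $a$ is $(1-w)^3a^{-6}$, and $\Gamma(a,1)=a^3(1-a^{-2})^2(1+a-a^2)$. So $\Gamma$ is a non-zero Laurent polynomial in $a$ modulo every prime of $\Lambda$, and (3) follows.

(4) The class $Y$ requires the three inner colours to be distinct. Expand in $\varepsilon=a-1$. A term contributing to $k$ must depend on the colours of $v_2$ and $v_3$, and it must cut one $\s$-edge. So it has order at least $3$ in $\varepsilon$, and the terms of order $3$ carry the factor
$$\varepsilon^2\big([v_3=u_1]-[v_3=u_3]\big)\big([v_2=u_3]+2[v_2=u_2]\big).$$
Cutting $\s(a^{-2})$, $\s(a^{-1})$ or $\s(a^3)$ has weight $2\varepsilon w$, $\varepsilon w$ or $-3\varepsilon w$ to first order. After summing over the inner colours, the coefficient of $\varepsilon^2[v_1=v_2=v_3]$ in these three cases is $Q$, $-2Q$ and $2Q(Q-2)$. Hence, up to a power of $\mu$, we get $k(H_nY)=-6(Q-2)\varepsilon^3+O(\varepsilon^4)$. Under the specialization, $Q\to4$ as $q\to1$.
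\end{proof}

\section{Multiplication and addition}\label{S3}

\subsection{Brunnian constructions}
Draw $D$ with its endpoints on the left and a disc $\Omega$ on the right, so that the control band and the third band run horizontally into $\Omega$. Stretch the data cap to the right, above them. Below them, attach a number of boxes to $\Omega$, each by three adjacent horizontal bands. We reverse all orientations in a box if this is needed.

Regard the control band, the bands of the boxes, and one edge of the data cap (the \emph{data strand}) as the strands of a pure braid. Inserting a pure braid $\beta$ gives a tangle $N(\beta)$, which is multilinear in the boxes. Two facts will be used throughout. Capping a band deletes its strand from $\beta$. An admissible box whose bands are not involved in $\beta$ can be removed by an isotopy.

Let $A_s$ be the standard pure braid generator linking the control band with the strand $s$. For a list of strands $S=(s_1,\dots,s_m)$ put
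$$\beta_S=[\dots[[A_{s_1},A_{s_2}],A_{s_3}],\dots,A_{s_m}].$$
This braid becomes trivial when the control band or any $s_i$ is deleted. So if $\beta$ is a product of such braids and the boxes are admissible, then $N(\beta)$ is controlled. If the data strand is not involved, then $N(\beta)$ consists of the data cap and a pinned tangle $Z(\beta)$, and
$$N(\beta)=D+y(Z(\beta))D_p.$$

Our lists will always have the following form. They go through some of the boxes in their order along $\partial\Omega$, taking from each the bands $(1,2)$ or $(1,3,2)$. The first box contributes $(1,2)$. The data strand, if present, comes last.

\begin{lemma}\label{nonzero}
Fill each box involved in $S$ with $\delta_{12}$ or $\delta_{123}$, according to whether it contributes two or three bands. Fill the other boxes with admissible tangles.
\begin{enumerate}
\item If $S$ omits the data strand, then $N(\beta_S)-N(1)$ is a non-zero multiple of $D_p$.
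\item Suppose $S$ contains the data strand, let $\beta$ be any pure braid, and let $n\geq1$. After a suitable number of full twists in the third band, $k\big(H_n(N(\beta_S\beta)-N(\beta))\big)\neq0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Specialize as in Proposition~\ref{hex}(4), put $q=e^{\hbar}$, and apply the Reshetikhin--Turaev functor of $U_\hbar(\mathfrak{sl}_2)$ on $\C^2$ \cite{kas}. The five planar diagrams remain independent. We have $A_s=1+\hbar\, t_s+O(\hbar^2)$, where $t_s$ is a non-zero multiple of the Casimir tensor acting on the control band and on $s$. So the leading term of $\beta_S-1$ is the iterated commutator of the $t_s$. It suffices to evaluate this term at $\hbar=0$, where $\beta$ acts trivially.

At $\hbar=0$ a band carries ${\rm End}(\C^2)$, and the matrices of the bands are multiplied along $\partial\Omega$. For $x\in\C^3$ write $\hat x=\sum x_j\sigma_j$, with $\sigma_j$ the Pauli matrices, and let $e_j$ be the standard basis of $\C^3$. Up to a constant, $x$ acts on traceless matrices by the cross product, and it kills the scalars. If the bands of a box are acted on by $x,x'$ or by $x,x',x''$, then up to constants the box contributes
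\begin{align*}
\sum_j\widehat{x\times e_j}\ \widehat{x'\times e_j}&=2\,x\cdot x'+i\,\widehat{x\times x'},\\
\sum_{j,k,l}\epsilon_{jkl}\,\widehat{x\times e_j}\ \widehat{x'\times e_k}\ \widehat{x''\times e_l}&=2(x'\cdot x'')\hat x-2(x\cdot x')\hat x''.
\end{align*}

Keep track of the tensor in $\C^3\otimes{\rm End}(\C^2)$ formed by the iterated cross product and the product of these matrices. The first box gives $2i\psi$, where $\psi=\sum e_j\otimes\sigma_j$. Each further box multiplies $\psi$ by a scalar. The scalar is $-4-2=-6$ for a box $(1,2)$ and $-2(-1+2)\cdot2i=-4i$ for a box $(1,3,2)$.

Now pair the control band and the third band with $\hat x$ and $\hat x'$. In case (1) we obtain a non-zero multiple of $\sum_j{\rm tr}(\sigma_j[\sigma_j,\hat x]\hat x')=8\,x\cdot x'$. In case (2), pair the data band with $\hat x''$ as well. We obtain a non-zero multiple of
$$\sum_j\det\big(e_j,(e_j\times x'')\times x,x'\big)=\det(x,x'',x').$$

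So in case (2), the component of $N(\beta_S\beta)-N(\beta)$ with $p$ in all three bands is non-zero. For $\mathfrak{sl}_2$ it is a multiple of $Y$. Twisting the third band scales this component by a power of $\l$. The only other component contributing to $k$ has $e$ in the third band and is unchanged. Proposition~\ref{hex}(4) finishes the proof.
\end{proof}

As a first application, take one box $B(T)$ with $y(T)=y\in\Y$, and let $S$ consist of its bands $1,2$ and the data strand. Twist the third band as in the lemma and call the result $N_y$. Inserting $e$ in the data band, we have
\begin{equation}\label{base}
e\,N_y=D_e+\l^j(1+yt)D_p,\qquad k(H_nN_y)=yb,
\end{equation}
where $j\in\Z$ and $t,b\in\Lambda$ do not depend on $y$, and $b\ne0$. In particular, admissible boxes with $k\neq0$ exist.

\subsection{Multiplication}
Take two admissible boxes with coefficients $(h_i,k_i)$, and let $S$ consist of the bands $1,2$ of both. The terms $\delta_\emptyset,\delta_{13},\delta_{23}$ cap a band of $S$, so they do not contribute to $N(\beta_S)-N(1)$. Hence
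\begin{equation}\label{mult}
y(Z(\beta_S))=c\,h_1h_2+c'h_1k_2+c''k_1h_2+c'''k_1k_2,
\end{equation}
with constants in $\Lambda$, and $c\neq0$ by Lemma~\ref{nonzero}. Using boxes of the form $B(T)$ we get
\begin{equation}\label{prod}
y,y'\in\Y\ \Longrightarrow\ c\,yy'\in\Y .
\end{equation}
In particular $\Y$ contains a pair of opposite elements
$$y_*=c^2(\l^{-1}-1)^2(\l^2-1),\qquad -y_*=c^2(\l-1)^2(\l^{-2}-1).$$

\subsection{Addition}

\begin{prop}\label{add}
Let $m\geq2$ and $\epsilon_1,\dots,\epsilon_m\in\{\pm1\}$. There are a product $\beta$ of braids $\beta_S$ omitting the data strand, some auxiliary boxes $B(T_j)$, and $C,C_0\in\Lambda$, with the following properties. The element $C$ divides an element of $\Y$, and for all admissible boxes $O_1,\dots,O_m$ with $k(O_j)\neq0$,
$$y(Z(\beta))=k(O_1)\cdots k(O_m)\Big(C\sum_j\epsilon_jX(O_j)+C_0\Big).$$
\end{prop}

\begin{proof}
Place $m$ auxiliary boxes first, and write $y_j=y(T_j)$. Let $S_j$ consist of the bands $1,2$ of $B(T_j)$ and all bands of $O_1,\dots,O_m$ except band $3$ of $O_j$. Put $\beta=\beta_{S_1}\cdots\beta_{S_m}$.

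Expand the $O_i$ in the planar basis. The braid becomes trivial unless every $O_i$ contributes $\delta_{12}$ or $\delta_{123}$, and at most one contributes $\delta_{12}$. If $O_j$ contributes $\delta_{12}$, only $\beta_{S_j}$ survives. Therefore
$$y(Z(\beta))=\sum_jC_jy_j\,h(O_j)\prod_{i\neq j}k(O_i)+C_0\prod_ik(O_i).$$
Here $C_j\neq0$ by Lemma~\ref{nonzero}, and $C_j$ does not depend on the auxiliary boxes.

It remains to equalize the coefficients. Evaluate the formula with all $T_i=\tau$, with $O_j=B(\tau)$, and with one fixed box having $k\ne0$ in the other places. This gives $C_js\in\Y$, where $s\neq0$ does not depend on $j$. By \eqref{prod} we may now choose the $T_j$ so that $y_j=\epsilon_jc^{m-1}y_*\prod_{i\neq j}(C_is)$. Then $C=\epsilon_jC_jy_j$ is independent of $j$. It divides an element of $\Y$, again by \eqref{prod}.
\end{proof}

\section{Sums of differences}\label{S4}

\subsection{Differences and slopes}
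Let $\D\subset F$ be the set of all differences
$$X(H_nN)-X(H_nN'),$$
where $n\geq1$, the tangles $N,N'$ are controlled, $N-N'$ is a multiple of $D_p$, and $k(H_nN)\neq0$. The two boxes have the same $k$, by Proposition~\ref{hex}(3). Clearly $0\in\D=-\D$. Twisting both data bands multiplies $k$ by $\l^{\pm1}$ and fixes $N-N'$, so $\l^{\pm1}\D\subset\D$.

\begin{lemma}\label{slopes}
For each $n$ there are non-zero $b_n,b_n'\in\Lambda$ such that
$$\frac{\gamma_n}{y\,b_n}(\xi+\eta)\in\D\qquad\text{and}\qquad\frac{\gamma_n(cX(O)+c')}{b_n'}\,\xi\in\D$$
for all $\xi,\eta\in\D$, all $y\in\Y$, and all admissible $O$ with $k(O)\neq0$.
\end{lemma}

\begin{proof}
Take $\beta$ from Proposition~\ref{add}, with $m=2$ and both signs positive. Add a new box $B(T)$ in first position. Let $S$ consist of its bands $1,2$, all bands of $O_1,O_2$, and the data strand. Then
$$N(\beta_S\beta)=D+y(Z(\beta))D_p+y(T)k(O_1)k(O_2)W,$$
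where $W=W(\beta_S,\beta)$ does not depend on $T,O_1,O_2$. After twisting the third band, $b=k(H_nW)\neq0$ by Lemma~\ref{nonzero}.

Let $\xi=X(O_1)-X(O_1')$ and $\eta=X(O_2)-X(O_2')$, as in the definition of $\D$. Passing from $(O_1,O_2)$ to $(O_1',O_2')$ changes only the coefficient of $D_p$. Hence $\D$ contains $\gamma_nC(\xi+\eta)/(y(T)b)$, up to a power of $\l$. Choose $y_C\in\Y$ divisible by $C$ and take $y(T)=c\,y_Cy$. This proves the first claim.

The second claim is proved in the same way, using \eqref{mult} with $O_2=O$ and $T=\tau$.
\end{proof}

Let $\Sigma\subset F$ be the monoid generated by $\l^{\pm1}$ and by the factors
\begin{equation}\label{gens}
\frac{\gamma_n}{y\,b_n},\qquad \frac{\gamma_n(cX(O)+c')}{b_n'}
\end{equation}
of Lemma~\ref{slopes}. We call its elements \emph{slopes}. They satisfy $\Sigma\D\subset\D$. Let $R$ be the subring of $F$ generated by $\Sigma$, and put $\alpha_n=\gamma_n/((\l-1)b_n)$. Our next goal is to prove that $R$ contains $\Lambda$.

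\subsection{Boxes with large $X$}

\begin{lemma}\label{large}
Let $\Lambda\to\kappa$ be a homomorphism to a field with a non-archimedean absolute value. Assume that $|\l|=1$, $|w|>1$, $|z^2|>1$, and that $\gamma_n\neq0$ in $\kappa$. Then for every $M$ there is a controlled tangle $N$ such that $k(H_nN)\neq0$ in $\Lambda$ and $|h(H_nN)|>M|k(H_nN)|$ in $\kappa$.
\end{lemma}

\begin{proof}
We complete $\kappa$ and adjoin $\mu$.

\smallskip
\emph{Step 1: a $2$-string tangle close to $U$.}
Write the class of a $2$-string tangle as a multiple of $U-\mu\varrho I/(1-\l)$, so that $t_0/t_1=1-(1-\l)/\varrho$.

We use two products. The first is vertical stacking, written $\parallel$. For the second, written $*$, add a crossing on the right of each factor, chosen so that $I$ becomes a positive crossing of two downward strands. Then stack the factors vertically and add the opposite crossing. Both products have unit $U$, and $I\parallel I=\mu I$ and $I*I=\l U+(1-\l)I/\mu$. So they act on $\varrho$ by
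$$\varrho+\varrho'-\frac{Q}{1-\l}\varrho\varrho'\qquad\text{and}\qquad\frac{\varrho+\varrho'-\varrho\varrho'}{1+\varrho\varrho'/z^2}.$$

For a tangle $T$ put $T'=\tau^{-1}T^\dagger$ and
$$\Phi(T)=(\tau^{-1}\parallel T')*(T'\parallel T').$$
Note that $\Phi(I)$ is isotopic to $\tau^{-1}$.

Suppose that $T=I+yp$ with $|y|\geq1$. Then $\varrho(\tau^{-1})=1$ and $\varrho(T')^{-1}=1+\l Q(1+y^{-1})/(1-\l)$. Work modulo the elements of absolute value at most $|Q/(1-\l)|=|1-\l|/|z^2|<1$. Both factors of $\Phi(T)$ have $\varrho\equiv2$, so $\varrho(\Phi(T))\equiv2+2-4=0$. Hence $|t_0|>|t_1|$ for $\Phi(T)$. Also $t_0\neq0$ for $T^\dagger$. So $|t_1/t_0|$ is arbitrarily small for $\Phi(T)^iT^\dagger$ when $i$ is large.

\smallskip
\emph{Step 2: a template.}
Join the third band to the data band by the tangle $\Phi(T)^iT^\dagger$, with $T=A^l(I)$ as in Lemma~\ref{amp}. Call the innermost copies of $I$ the \emph{sites}. This tangle is isotopic to the two caps on $\{4,5\}$ and $\{6,1\}$. We place the last factor with its terminal $x_1$ on the side of the third band, so that both strands of every site belong to the arc from $5$ to $4$.

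Push a finger out of this arc near $5$. Run it as a band alongside the whole arc, and let it end on $\{2,3\}$. The finger passes each site twice. On one of these passages, let it make a full turn around the other strand of the site, together with the part of the finger accompanying that strand.

Let $T_g=A^g(\tau)$. Insert the tangle $K^gT_g$, on the finger and its neighbouring strand, at the beginning and the end of the finger and just before and after each full turn. All exits point towards $\{2,3\}$. Call the result $N_g$. It is controlled, because the finger retracts once it is capped.

\smallskip
\emph{Step 3: the limit $g\to\infty$.}
We have $|\theta|=|G|=|z^2|>1$ and $T_g=e+(1+(\l-1)G^g)p$. Since $eK=e$, the class $K^ge$ is bounded by a constant times $|\l(1+z^2)\theta|^g$. So by \eqref{kernel}, suitable multiples of $K^gT_g$ converge to $\Pi$.

Since $\Pi$ factors through one strand, a stretch of finger and arc between two copies of $\Pi$ collapses to the arc itself, unless it makes a full turn. The root of the finger contributes a non-zero scalar.

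A stretch which makes a full turn replaces its site by some class $t_0e+t_1p$. To find $t_0$, cap the site at both ends. The turn then slides onto the strand carrying the finger and becomes a twist, so $t_0$ is a power of $\l$. To find $t_1$, close the site along the band. The other strand becomes a ring around the finger. This ring is a vertex with edges $\c(\l)$ and $\c(\l^{-1})$, so it acts on $p$ by $\mu(1+z^2)$. Hence $t_0+(Q-1)t_1=Q(1+z^2)$.

It follows that $t_1\neq t_0$ in $\kappa$. Thus every site becomes a multiple of $I+y_0p$ with $y_0\neq0$, and $T$ becomes a multiple of $I+G^ly_0p$.

Now let $(t_0,t_1)$ be the coefficients of $\Phi(T)^iT^\dagger$ for this $T$. We have shown that suitable multiples of $N_g$ converge to
$$t_0\,\mu^{-1}D_p+t_1N^{(1)}.$$
The class $N^{(1)}$ is independent of $i$ and $l$, and its component with $p$ in all three bands is $Y$. By Proposition~\ref{hex}(4) we can twist the third band so that $k(H_nN^{(1)})\neq0$ in $F(\mu)$.

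Choose $l$ so that $|G^ly_0|\geq1$ and $t_1\neq0$ in $F(\mu)$. The second condition excludes only finitely many $l$. Indeed, the coefficient $t_1$ of $\Phi(I+yp)$ is a polynomial in $y$ which is non-zero at $y=0$. Then choose $i$ large. By Step 1 and $\gamma_n\neq0$, the limit satisfies $|h|>M|k|$, and so does $N_g$ for large $g$.

Finally, Step 3 also holds for the absolute value on $F$ given by the degree in $w$. There the limit has $k\neq0$, so $k(H_nN_g)\neq0$ in $\Lambda$ for large $g$.
\end{proof}

\subsection{The ring of slopes}

\begin{prop}\label{ring}
The ring $R$ contains $\Lambda$, every element of $\Y$ is a unit of $R$, and the $\alpha_n$ generate the unit ideal of $R$.
\end{prop}

\begin{proof}
Let $\O$ be a valuation ring of $F$ containing $R$, with valuation $v$. Then $v(\l)=0$.

\smallskip
\emph{Claim 1. If $w\in\O$, then all $y\in\Y$ and some $\gamma_n$ are units of $\O$.}

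Suppose that $v(y)>0$. By \eqref{prod} and \eqref{gens}, $v(\gamma_n)\geq v(c^{g-1}y^g)\geq g\,v(y)$ for all $n$ and $g$. So every $\gamma_n$ lies in the prime $\Lambda\cap\bigcap_gy^g\O$. By Proposition~\ref{hex}(3), this prime contains some $y'=\l^m-1\in\Y$. Thus $v(y')\geq g\,v(y)$ for all $g$.

The argument can be repeated with $y'$, indefinitely. This is impossible, because $v$ has finite rank. So $\Y$ consists of units. In particular $\l$ is not a root of unity in the residue field, and Proposition~\ref{hex}(3) gives the rest of the claim.

\smallskip
\emph{Claim 2. We have $w\in\O$.}

Suppose not. Let $\kappa$ be the residue field of the valuation ring $\O[w]$. The image of $\O$ is a valuation ring of $\kappa$. Its rank one coarsening gives a non-archimedean absolute value with $|w|>1$ and $|s|\leq1$ for all $s\in R$.

By Claim 1 for $\O[w]$, the elements of $\Y$, the constant $c$ and some $\gamma_n$ are non-zero in $\kappa$. So \eqref{gens} has two consequences:
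\begin{itemize}
\item[(a)] $|y|$ is bounded away from $0$ on $\Y$;
\item[(b)] there is an $M$ with $|h(O)|\leq M|k(O)|$ for all admissible $O$ with $k(O)\ne0$ in $\Lambda$.
\end{itemize}

If $|z^2|>1$, then Lemma~\ref{large} contradicts (b). If $|z^2|\leq1$, then $|\l-1|<1$, since $|w|>1$. When $|z^2|<1$ we get $|G|<1$, and the elements $(\l-1)G^g\in\Y$ contradict (a).

There remains the case $|z^2|=1$. Formula \eqref{pairing} gives $\nu(\l-1)y\in\Z[\l^{\pm1},z^2]$, so $|y|\leq|\l-1|$ for all $y\in\Y$. Applied to $c(\l-1)^2$, this gives $|c|\leq|\l-1|^{-1}$. The product $A(\tau)A(\tau^{-1})$ has $y=\l^{-1}(\l-1)^2G(1-G)$, so $|cy|<1$. Then the elements $c^{g-1}y^g$ contradict (a). This proves Claim 2.

\smallskip
So every such $\O$ contains $\Lambda$. If $\gamma_n$ is a unit of $\O$, then so is $\alpha_n$, because $\alpha_n\in\O$ and its denominator lies in $\Lambda$. Every maximal ideal of $R$ is the centre of some $\O$. Hence the $\alpha_n$ generate the unit ideal, and $\l-1$ is a unit of $R$.

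For $y\in\Y$, all the elements $\alpha_n/(cy)$ are slopes, so $1/(cy)\in R$. Since $cy$ lies in every $\O$, it is integral over $R$, and so it is a unit of $R$. Taking $y=\l-1$ shows that $c$ is a unit, and therefore every $y\in\Y$ is a unit of $R$. Finally $(\l-1)G\in\Y$ gives $z^2\in R$, and so $w\in R$.
\end{proof}

\subsection{Bounded generation}
For $r\in R$, let $\|r\|$ be the least number of terms needed to write $r$ as a sum of elements of $\pm\Sigma$.

\begin{lemma}\label{growth}
For every $r\in R$ we have $\lim_{g}\|r^g\|^{1/g}\leq1$.
\end{lemma}

\begin{proof}
The norm is integer-valued and submultiplicative, so $R$ is a Banach ring. By \cite[Theorem~1.3.1]{be}, the limit is the maximum of $|r|$ over all multiplicative seminorms bounded by $\|\cdot\|$. Such a seminorm is at most $1$ on $\Sigma$. If it is non-archimedean, then it is at most $1$ on all of $R$.

Otherwise, by Ostrowski's theorem, there is a homomorphism $\varphi:R\to\C$ with $|\varphi(s)|\leq1$ on $\Sigma$. Then $|\varphi(\l)|=1$, and $\varphi(\alpha_n)\neq0$ for some $n$. The slopes $\alpha_n(\l-1)/(\l^m-1)$ show that $|\varphi(\l)^m-1|$ is bounded away from $0$ for $m\geq1$. This is impossible on the unit circle.
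\end{proof}

\begin{thm}\label{bounded}
There is an integer $M$ such that every element of $R$ is a sum of $M$ elements of $\D$.
\end{thm}

\begin{proof}
The additive group $\A$ generated by $\D$ is an $R$-module. We first show that $1\in\A$.

Let $N_y'$ be obtained from the tangle $N_y$ of \eqref{base} by a positive twist in the control band and a negative twist in the data band. Since $N_y$ is controlled, its component with $p$ in the data band also has $p$ in the control band, so this component is unchanged. Hence $N_y'-N_y=\l^j(\l-1)(1+yt)D_p$, and so $\gamma_n(1+yt)\in\A$. Using $y=\l-1$ and $y=\l^2-1$ to eliminate $t$, we get $\gamma_n\in\A$. The $\gamma_n$ generate the unit ideal of $R$, so $R\subset\A$.

For $\xi\in\A$, let $\ell(\xi)$ be the least number of elements of $\D$ with sum $\xi$. We have $\ell(r\xi)\leq\|r\|\,\ell(\xi)$. By Lemma~\ref{slopes} we also have $\ell(\alpha_n\xi)\leq\lceil\ell(\xi)/2\rceil$, and hence
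$$\ell(\alpha_n^g\xi)\leq2^{-g}\ell(\xi)+1 .$$

Write $1=\sum_{n=1}^mr_n\alpha_n$ with $r_n\in R$, and raise this equation to the power $mg$. We obtain $1=\sum_{n=1}^m\alpha_n^g\,r_{n,g}$. Each $r_{n,g}$ is a sum of polynomially many monomials of degree $O(g)$ in the $r_i$ and $\alpha_i$, with integer coefficients of size $e^{O(g)}$.

Write these coefficients in base $2$, and apply Lemma~\ref{growth} to $2$, the $r_i$ and the $\alpha_i$. It shows that $\|r_{n,g}\|$ grows subexponentially in $g$. Fix $g$ with $\sum_n\|r_{n,g}\|\leq2^{g-1}$. Then for all $\xi\in\A$,
$$\ell(\xi)\leq\sum_{n=1}^m\big(2^{-g}\|r_{n,g}\|\,\ell(\xi)+1\big)\leq\tfrac12\ell(\xi)+m .$$
So $\ell(\xi)\leq2m$.
\end{proof}

\section{Proof of the main results}\label{S5}

\subsection{A tangle with the class of a band}
We first prepare one box. In \eqref{base} take $n=1$, and choose $y$ with $1+yt\neq0$. Twist the control band of $N_y$, if necessary, so that $h(H_1(eN_y))\neq0$. Then tie a trefoil in the data band and apply $H_1$. Call the resulting admissible box $O_0$.

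The trefoil multiplies the component with $p$ in the data band by a scalar congruent to $1$ modulo $\l-1$, so $k(O_0)\neq0$. Let $O_0'$ be obtained by adding one more full twist to the same band. The twist scales that component by $\l$ and fixes the other one. Therefore $X(O_0')\neq X(O_0)$.

Apply Proposition~\ref{add} with $m=2M+2$ and alternating signs, where $M$ is given by Theorem~\ref{bounded}. By Proposition~\ref{ring}, $-C_0/C\in R$. So we can write
$$-C_0/C=\xi_1+\dots+\xi_M,\qquad \xi_i\in\D .$$
Fill the first $2M$ boxes with pairs representing the $\xi_i$, and fill the last two with $O_0$. We obtain a pinned tangle $Z$ with $y(Z)=0$. That is,
\begin{equation}\label{final}
Z=I\quad\text{in the skein.}
\end{equation}
Let $Z'$ be the pinned tangle obtained by replacing one copy of $O_0$ with $O_0'$. Then $y(Z')\neq0$.

\subsection{Proof of Theorem~\ref{T2}}
Let $J\subset V$ be the closure of $Z^\dagger$ along the core of $V$. It is unknotted in $S^3$, since $Z$ is pinned. By \eqref{final} it has the class of the closure of $U$, which is a trivial circle. Let $\omega$ be the core of the complementary solid torus. It remains to show that $J\cup\omega$ is not split.

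Let $J'$ be defined in the same way from $Z'$. By \eqref{pairing}, a full twist along $\omega$ turns $J'$ into a knot with $P=1-\nu(\l-1)y(Z')\neq1$. So $J'\cup\omega$ is not split.

The links $J\cup\omega$ and $J'\cup\omega$ differ only in the framing of one band, which is tied in a trefoil. Hence they are images $f(L_0)$ and $f'(L_0)$ of one link $L_0$ in a solid torus $V_0$, under two orientation-preserving embeddings onto a neighbourhood of a trefoil. Suppose that $f(L_0)$ is split.

If $\partial V_0$ is compressible in $V_0\setminus L_0$, then $L_0$ lies in a ball, and $f'(L_0)$ is isotopic to $f(L_0)$. Otherwise $f(\partial V_0)$ is incompressible in the complement of $f(L_0)$, so there is a splitting sphere disjoint from it. This sphere lies in $f(V_0)$, where it bounds a ball containing one component of the link. In both cases $f'(L_0)$ is split, which is a contradiction.\qed

\subsection{Proof of Theorem~\ref{T1}}
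Embed $V$ as a neighbourhood of a non-trivial knot $K_0$. The image of $J$ has $P=1$. Since $J$ lies in no ball of $V$, this image is a satellite of $K_0$. By Schubert's theorem \cite{sch}, its bridge number is at least that of $K_0$. Letting the bridge number of $K_0$ tend to infinity gives infinitely many knots.\qed

\subsection{Proof of Theorem~\ref{T3}}
(1) Tie one of the knots of Theorem~\ref{T1} in a component of $L$. This changes neither the linking numbers nor the value of $P$ on any sublink. By \eqref{lick} it does not change $\Theta$. The resulting links have unbounded bridge number.

(2) Present $L$ as a closed braid. Embed $V$ as a thin neighbourhood of the braid axis, and consider the link $L\cup J$. By Theorem~\ref{T2}, the linking numbers and the values of $P$ on all sublinks are the same as when $J$ is replaced by a split unknot. So the same holds for $\Theta$.

Every component of $L$ links the axis, so the exterior of $L\cup V$ is irreducible and $\partial V$ is incompressible in it. The same is true of $V\setminus J$, because $J$ lies in no ball. Hence the complement of $L\cup J$ is irreducible, and the link is not split.\qed

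\section{Further research directions}\label{S6}

\subsection{Explicit examples}
Proposition~\ref{ring} and Lemma~\ref{growth} are proved by contradiction, and we have made no attempt to bound the size of $J$. It would be interesting to have a diagram of a knot with $P=1$, and to find a hyperbolic example.

\subsection{Other skein invariants}
We used repeatedly that the skein of $2$-string tangles has rank two. We do not know whether the argument can be adapted to the Kauffman polynomial, or to a finite collection of coloured Homflypt polynomials.

\end{document}
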